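# Differentially Private Interior Points and Thresholds with Optimal Sample Size

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to a universal constant, the sample size needed to release a value between the minimum and the maximum of a dataset in $\{1,\dots,N\}$ under $(\epsilon,\delta)$-Differential Privacy (DP). With $L=\max\{1,\log^*N-\log^*(\epsilon/\delta)\}$, the answer is $\epsilon^{-1}L\log\min\{N,\epsilon/\delta\}$ whenever $\epsilon\le1$ and $0<\delta\le\epsilon/(2L^2)$. The best earlier bound known to us that is nearly linear in $\log^*N$ is quadratic in $\log(1/\delta)$. Our mechanism is built from the recurrence behind the uniformly most powerful DP test for binomial data, and on large domains it succeeds with probability one. We also show that a dataset can be sliced adaptively any number of times at a constant cost in privacy. As an application, we obtain the optimal sample complexity of privately learning thresholds and axis-aligned rectangles, for both proper and improper learners.

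## 1 Introduction

Some tasks that are trivial in classical statistics become difficult under Differential Privacy (Dwork et al., 2006). The standard example is the *interior point problem*: given $n$ values in $\{1,\dots,N\}$, report any value between the smallest and the largest. One observation suffices without privacy, while under DP the sample size must grow with $N$. Private medians, quantiles and distribution functions all require solving this problem. It also governs private learning of threshold functions.

Awan and Slavković (2018) studied a different question, the optimal DP test for a binomial proportion. They read the DP inequalities as a recurrence for the rejection probability, and showed that the best test rises as fast as this recurrence permits. When $\delta>0$, that test moves from exactly $0$ to exactly $1$ in finitely many steps, and it corresponds to noise with bounded support. In this paper, we use their idea to find the optimal sample size for the interior point problem.

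**Related work** Beimel et al. (2013) showed that when $\delta>0$, the dependence on $N$ can be as small as $2^{O(\log^*N)}$. Bun et al. (2015) isolated the interior point problem, improved this bound, and proved that $\Omega(\log^*N)$ observations are necessary. A lower bound of the form $\epsilon^{-1}\log^*N\log(1/\delta)$ is recorded in Vadhan (2017). Kaplan et al. (2020) reduced the upper bound to about $\epsilon^{-1}(\log^*N\log(1/\delta))^{3/2}$. The closest work to ours is Cohen et al. (2023), whose Reorder-Slice-Compute method achieves, at constant confidence,
$$n=O\left(\frac{\log^*N}{\epsilon}\,\log^2\frac{\log^*N}{\delta}\right).$$
To our knowledge, the remaining factor of $\log(1/\delta)$ has not been removed. It arises because their slices have random sizes, so that one individual may affect about $\log(1/\delta)$ of them. Noisy slices also appear in Sadigurschi and Stemmer (2021) for rectangles, and in Aamand et al. (2025) for quantiles.

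For improper learning of thresholds, Feldman and Xiao (2015) prove a lower bound of order $\log N$ when $\delta=0$. Alon et al. (2019) use Ramsey theory to prove one of order $\log^*N$ for small $\delta>0$. Fioravanti et al. (2024) generalize the latter, using a reduction from interior points along a random branch of a tree. Outside of testing, the recurrence of Awan and Slavković (2018) also gives the optimal rule for partition selection (Desfontaines et al., 2022).

**Our contributions** In Theorem 4.2, we show that if each slice has a *fixed* size and is followed by a *discarded* buffer of random size, then an individual pays for only one slice. We combine this device with the tree recursion of Kaplan et al. (2020) and Cohen et al. (2023). The result, Theorem 5.4, is a mechanism that always returns an interior point, with sample size linear in both $\log^*N$ and $\log(1/\delta)$. Theorem 6.2 gives matching upper and lower bounds for every domain size. Its lower bound adapts existing arguments, and the upper bound is our main contribution. In Theorem 7.1, we find the sample complexity of learning thresholds and rectangles, including a lower bound for improper learners that retains the factor $\log(1/\delta)$.

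## 2 Background and notation

We write $[N]=\{1,\dots,N\}$, and $\log$ has base $2$. Let $T_0=1$ and $T_{j+1}=2^{T_j}$. Then $\log^*x$ is the least $j$ with $x\le T_j$. All constants in $O$, $\Omega$ and $\Theta$ are universal.

For distributions $P$ and $Q$, write $P\preceq_{a,\eta}Q$ if $P(E)\le aQ(E)+\eta$ for all events $E$. Equivalently, $\mathbb E_Pf\le a\,\mathbb E_Qf+\eta$ for every test $f$ with values in $[0,1]$. This relation is preserved by common post-processing and by mixing with common weights. Moreover,
$$P\preceq_{a,\eta}Q\preceq_{a',\eta'}R\quad\text{implies}\quad P\preceq_{aa',\,\eta+a\eta'}R.\tag{1}$$

**Definition 2.1** (Differential Privacy). A mechanism $\{P_X\mid X\in\mathcal X^n\}$ satisfies *$(\epsilon,\delta)$-DP* if $P_X\preceq_{e^\epsilon,\delta}P_{X'}$ whenever $X$ and $X'$ differ in one entry.

To apply such a mechanism to a multiset, we list the elements in random order. In the proofs we call two multisets *adjacent* if one is obtained from the other by adding a point.

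**Proposition 2.2** (Subsampling: Balle et al., 2018). *Suppose a mechanism on $\mathcal X^{n_0}$ satisfies $(\ln a,\eta)$-DP. Running it on $n_0$ of $n$ records, sampled without replacement, satisfies $(\ln(1+\rho(a-1)),\rho\eta)$-DP, where $\rho=n_0/n$.*

**Definition 2.3** (Interior point). An *interior point* of a multiset $S$ is an integer $z$ with $\min S\le z\le\max S$. Let $n_{\rm IP}(N,\epsilon,\delta)$ be the least $n$ for which some $(\epsilon,\delta)$-DP mechanism on $[N]^n$ returns an interior point of every input with probability at least $9/10$.

Throughout, $N\ge2$, $0<\epsilon\le1$ and $0<\delta\le\epsilon/2$. We set
$$r=\frac\epsilon\delta,\qquad L=\max\{1,\ \log^*N-\log^*r\},\qquad n^*=\frac L\epsilon\log\min\{N,r\}.$$

## 3 The extremal test and its noise distribution

Changing one record can raise a probability from $p$ to at most $e^\epsilon p+\delta$. Following Awan and Slavković (2018), we consider the sequence that makes this constraint tight. Set $\phi_x=0$ for $x\le0$, and for $x\ge0$ let
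$$\phi_{x+1}=\min\{e^\epsilon\phi_x+\delta,\ 1\},\qquad\text{so that}\qquad \phi_x=\min\left\{\delta\,\frac{e^{x\epsilon}-1}{e^\epsilon-1},\ 1\right\}.\tag{2}$$
Their test also obeys a constraint on $1-\phi_x$, which we will not need. The sequence first equals $1$ at
$$w=\left\lceil\epsilon^{-1}\ln\big(1+(e^\epsilon-1)/\delta\big)\right\rceil=O(\epsilon^{-1}\log r).$$
Our results say that each of $L$ levels of recursion costs about $w$ records. Lemma 3.1 is used for the lower bounds, and Lemmas 3.2 and 3.3 for the upper bounds.

**Lemma 3.1.** *If a mechanism satisfies $(\epsilon,\delta)$-DP and $X,X'$ differ in at most $j$ entries, then $P_X\preceq_{u,(u-1)/r}P_{X'}$ with $u=e^{j\epsilon}$.*

*Proof.* Iterate $p\mapsto e^\epsilon p+\delta$, and use $e^\epsilon-1\ge\epsilon$. ∎

Let $\nu$ be the distribution on $\{1,\dots,2w-1\}$ with $\nu(j)\propto e^{-\epsilon|j-w|}$. This truncated discrete Laplace law is a rounded Tulap distribution, in the terminology of Awan and Slavković (2018).

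**Lemma 3.2.** *If $W\sim\nu$, then $W\preceq_{e^\epsilon,\delta}W\pm1$ and $W\pm1\preceq_{e^\epsilon,\delta}W$.*

*Proof.* Consecutive masses in the support have ratio at most $e^\epsilon$. Each endpoint has mass at most $1/\sum_{i=0}^{w-1}e^{i\epsilon}$, which is at most $\delta$ because $\phi_w=1$. ∎

When $e^\epsilon=2$, the rising part of (2) is proportional to $2^x-1$. We use these numbers as weights in a variant of the exponential mechanism (McSherry and Talwar, 2007) and the choosing mechanism (Beimel et al., 2013). For nonnegative integer scores $q$ on a finite set, not all zero, let $\mathrm{Sel}(q)$ choose $c$ with probability proportional to $2^{q(c)}-1$. An element of score zero is never chosen.

**Lemma 3.3.** *Let $k\ge1$ and $\tau=1/(2^k-1)$. Suppose that $q\le q'\le q+1$, that $\max q\ge2k$, and that at most $2^k$ elements have $q=0<q'$. Then $\mathrm{Sel}(q)\preceq_{3,\tau}\mathrm{Sel}(q')$ and $\mathrm{Sel}(q')\preceq_{3,\tau}\mathrm{Sel}(q)$.*

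*Proof.* Let $u,u'$ be the weights, $Z,Z'$ their totals, and $P,P'$ the two laws. Then $u\le u'\le3u+I\{q=0<q'\}$, and $2^k/Z\le2^k/(2^{2k}-1)\le\tau$. Hence $P'(E)\le(3u(E)+2^k)/Z\le3P(E)+\tau$. Conversely, $P(E)\le P'(E)Z'/Z\le(3+\tau)P'(E)$. ∎

## 4 Slicing with a buffer

Suppose that we repeatedly sort the data, analyze the first few records, and delete them. One extra record can displace another from the first slice, which displaces another from the second, and so on. In this section we show that bounded noise in the right place stops this chain at its first step.

**Lemma 4.1.** *Deleting the $i$ smallest and the $j$ largest points from two adjacent multisets leaves multisets that are adjacent or both empty.*

*Proof.* By symmetry and iteration, it suffices to delete the maximum from $S\ne\emptyset$ and from $S+\{x\}$. If $x\ge\max S$, the results are $S-\{\max S\}$ and $S$. Otherwise they differ by $x$. ∎

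A *buffered slicing procedure* runs for a fixed, arbitrary number of rounds. In each round it chooses, from its earlier outputs, a total order on $\mathcal X$, a size $t$, and an $(\epsilon,\delta)$-DP mechanism on $(\mathcal X\cup\{\bot\})^t$. It applies this mechanism to the first $t$ remaining points, padded with $\bot$ if necessary, and releases the result. It then deletes the first $t+W$ points, where $W\sim\nu$ is fresh and is not released.

**Theorem 4.2.** *Let $P,P'$ be the laws of all outputs of a buffered slicing procedure on two adjacent multisets. Then $P\preceq_{e^{2\epsilon},\,(1+e^\epsilon)\delta}P'$, regardless of the number of rounds.*

*Proof.* Let the inputs be $S_0$ and $S_1=S_0+\{x\}$. We use induction on the number of rounds. Sort $S_1$ by the first order, placing $x$ after its ties.

If $x$ is not among the first $t$ points, the two slices are equal. Condition on the first output and on $W$, which have the same joint law in both runs. By Lemma 4.1 the remaining multisets are adjacent or equal, so the induction hypothesis applies with no loss.

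If $x$ is among the first $t$ points, the padded slices differ in one entry. Also, what remains of $S_1$ with buffer $W$ is exactly what remains of $S_0$ with buffer $W-1$. The two transcripts are therefore the same randomized function of (first output, $W-1$) and of (first output, $W$), respectively. Each pair has independent coordinates, so Lemma 3.2 and (1) give the result in both directions. ∎

The fixed size is essential to this proof, since it makes the choice between the two cases independent of $W$.

## 5 Private interior points

The goal of this section is a mechanism that uses $O(Lw)$ records and never fails. We first build it at a constant privacy level, and then subsample. Fix an integer $k\ge2$ and put $\tau=1/(2^k-1)$. In Algorithm 1 and its analysis, $\phi$ and $\nu$ have parameters $(\ln2,\tau)$ in place of $(\epsilon,\delta)$, so that $w=k$.

View $[N]$ as the first leaves of a complete binary tree of height $h=\lceil\log N\rceil$. Number the levels $1,\dots,h+1$ from the root. The *candidates* of a node are its first leaf, its last leaf, and the last leaf of its left child if it has one. For multisets $S$ and $C$, we define the following.

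- The *depth* of $z$ is $q_S(z)=\min\{2k,\ \#\{x\in S:x\le z\},\ \#\{x\in S:x\ge z\}\}$. It is positive exactly at the interior points of $S$.
- The *balance* $b_C(v)$ of an internal node is the smaller of the numbers of points under its two children. Put $\Gamma(C)=\max_vb_C(v)$.
- A node is *heavy* if at least $5k$ points of $C$ lie under it.

Suppose that $\Gamma(C)<5k\le|C|$. Then the heavy nodes form a path from the root, since two incomparable heavy nodes would have a common ancestor of balance at least $5k$. Label each point by the level of its deepest heavy ancestor, counting a leaf as its own ancestor. Let $R(C)$ be the multiset of labels with the $5k$ largest deleted. It lies in the much smaller domain $[h+1]$.

This reduction follows Kaplan et al. (2020) and Cohen et al. (2023). So does our use of one noisy threshold for $\Gamma$ at all levels, which is the sparse vector technique of Dwork et al. (2009).

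**Lemma 5.1.** *Let $C'=C+\{x\}$, with $\Gamma(C')<5k<|C|$. Then $R(C)$ and $R(C')$ are adjacent. On every level up to the largest element of $R(C)\cup R(C')$, the multisets $C$ and $C'$ have the same heavy node.*

*Proof.* The heavy path of $C$ is an initial segment of that of $C'$. Say it ends on level $y_0$. Capping the labels of $C'$ at $y_0$ gives the labels of $C$ and one more. Labels above $y_0$ belong to points under a node that is heavy for $C'$ but not for $C$, so there are at most $5k$ of them. They are all deleted in forming $R(C')$. Thus $R(C')$ is unchanged by the capping and has no element above $y_0$. Adjacency follows from Lemma 4.1. ∎

Let $\ell(N)=0$ for $N\le2^k$, and $\ell(N)=1+\ell(\lceil\log N\rceil+1)$ otherwise.

> **Algorithm 1:** $\mathrm{Interior}(S,N,\theta)$
>
> INPUT: a multiset $S$ in $[N]$ with $|S|\ge13k(\ell(N)+1)$, and $\theta\in\{2k,\dots,4k\}$.
>
> 1. If $N\le2^k$, return a draw from $\mathrm{Sel}(q_S)$ over $[N]$.
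> 2. Draw independent $W_1,W_2\sim\nu$. Form the *core* $C$ by deleting the $2k+W_1$ smallest and the $2k+W_2$ largest points of $S$.
> 3. With probability $\phi_{\Gamma(C)-\theta}$, draw a node $v\sim\mathrm{Sel}(b_C)$.
> 4. Otherwise, set $y=\mathrm{Interior}(R(C),h+1,\theta)$, and let $v$ be the heavy node of $C$ on level $y$.
>
> OUTPUT: a draw from $\mathrm{Sel}(q_S)$ over the candidates of $v$.

Because $\phi_0=0$ and $\phi_k=1$, step 3 draws a node only if $\Gamma(C)>2k$, and step 4 runs only if $\Gamma(C)<5k$.

**Lemma 5.2.** *Algorithm 1 always returns an interior point of $S$. If $N>2^k$, then for any $C$ with $|C|\ge13k\ell(N)+5k$, steps 3 and 4 produce a node with a candidate that is an interior point of $C$.*

*Proof.* We use induction on $\ell(N)$. In step 1, a median has depth $2k$, and only points of positive depth are chosen.

In step 3, both children of $v$ are occupied, so the last leaf of the left child is interior to $C$. In step 4, we have $|R(C)|\ge13k\ell(N)$, so $y$ is interior to $R(C)$ by induction. Some label is at least $y$, so $v$ exists and is occupied. If $C$ has a point outside $v$, or if $v$ is a leaf, then the first or last leaf of $v$ is interior. Otherwise all labels are at least $y$, so some label equals $y$. That point lies under a child of $v$ that is not heavy. The other child is then also occupied, and the last leaf of the left child is interior.

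Finally, step 2 deletes at most $8k$ points, and every interior point of the core has depth $2k$ in $S$. So the last selection is well defined, and it returns a point of positive depth. ∎

Since the recursive call never fails, Lemma 5.1 shows that passing from $y$ to $v$ costs no privacy. Let $A(S,\theta)$ denote the output law of Algorithm 1.

**Lemma 5.3.** *Let $\ell=\ell(N)$ and $2k\le\theta<4k$. For valid inputs $S$ and $S'$:*

1. *$A(S,\theta)\preceq_{2,\,\ell\tau}A(S,\theta+1)$.*
2. *If $S$ and $S'$ are adjacent, in either order, then $A(S,\theta)\preceq_{12,\,7(\ell+1)\tau}A(S',\theta+1)$.*

*Proof Sketch.* Raising the threshold by one makes the second run at least as likely to recurse, so the stopping rule contributes a multiplicative loss only once. We then argue as in Theorem 4.2. If the extra point is far from both ends, the depths are unchanged and the cores are adjacent. If it is near an end, shifting one buffer makes the cores equal. ∎

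The factor $12$ does not depend on $\ell$. This gives our main upper bound.

**Theorem 5.4.** *For some $n=O(\epsilon^{-1}L\log r)$, there is an $(\epsilon,\delta)$-DP mechanism on $[N]^n$ that returns an interior point of every input with probability one.*

*Proof Sketch.* Take $k$ of order $\log(rL)$, draw $\theta-2k$ from $\nu$, and run Algorithm 1 on a subsample taken at a rate of order $\epsilon$. ∎

## 6 Optimal sample size

In this section we show that Theorem 5.4 cannot be improved on large domains. By Lemma 3.1, a group of about $\ln r/(8\epsilon)$ records behaves like one record with weak privacy. We apply a Ramsey argument, in the manner of Alon et al. (2019), to datasets made of $m$ such groups.

Consider a family $(P_A)$ of distributions on $[N]$, indexed by the $m$-element subsets $A\subset[N]$. Call it *smooth* if $P_A\preceq_{r^{1/4},\,2r^{-3/4}}P_{A'}$ whenever the increasing lists of $A$ and $A'$ differ in one position.

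**Lemma 6.1.** *Let $r\ge4096$, $2\le m\le\sqrt r$ and $\log^*N\ge\log^*r+2m+2$. There is a distribution $\lambda$ on $m$-element subsets of $[N]$ such that every smooth family satisfies*
$$\mathbb E_{A\sim\lambda}\,P_A([\min A,\max A])<1/2.$$

*Proof Sketch.* If a family succeeds on every $A$, Ramsey's theorem gives many sets that differ in one position and put substantial mass on disjoint intervals. This contradicts smoothness. The minimax theorem then supplies $\lambda$. ∎

**Theorem 6.2.** *If $\delta\le\epsilon/(2L^2)$, then*
$$n_{\rm IP}(N,\epsilon,\delta)=\Theta\left(\frac L\epsilon\,\log\min\left\{N,\frac\epsilon\delta\right\}\right).$$

*Proof.* For $N\ge r$, the upper bound is Theorem 5.4. For $N<r$, the exponential mechanism with the untruncated depth as its score needs $O(\epsilon^{-1}\log N)$ records (McSherry and Talwar, 2007).

For the lower bound, take a successful mechanism on $n$ records, and put $M=\min\{N,r\}\ge2$. On any fixed input, some $z$ has probability at most $1/N$. Comparing with the input $(z,\dots,z)$, Lemma 3.1 gives $9/10\le(2e^{n\epsilon}-1)/M$. Hence $e^{n\epsilon}\ge(0.9M+1)/2\ge M^{1/3}$, which suffices when $L<64$.

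Now let $L\ge64$, so that $r\ge8192$. Put
$$m=\lfloor L/4\rfloor,\qquad\kappa=\lceil\ln r/(8\epsilon)\rceil,\qquad\text{so that}\quad e^{\kappa\epsilon}\le er^{1/8}\le r^{1/4}.\tag{3}$$
Suppose that $n\le\kappa m$. Split the records into $m$ groups of size at most $\kappa$, and give group $i$ the $i$th smallest element of $A$. By Lemma 3.1, the output laws form a smooth family. This family succeeds with probability at least $9/10$ for every $A$, contradicting Lemma 6.1. Thus $n>\kappa m=\Omega(n^*)$. ∎

**Remark 6.3.** Some restriction on $\delta$ is necessary, since releasing a random record solves the problem with $n=\lceil1/\delta\rceil$. If, in addition, $\delta\le\epsilon^2$ and $\log^*(1/\delta)\le\frac12\log^*N$, then Theorem 6.2 reads $n_{\rm IP}=\Theta(\epsilon^{-1}\log^*N\log(1/\delta))$.

## 7 Application to learning thresholds and rectangles

A *threshold* is a set $\{x\in[N]:x\le t\}$, and a *rectangle* in $[N]^d$ is a product of $d$ intervals. Both may be empty. A learner sees $n$ independent points from an unknown distribution, labeled by membership in an unknown set from the class. It must return a classifier with error at most $\alpha$, with probability at least $9/10$. The learner is *proper* if its classifier belongs to the class. Privacy is required on all labeled datasets.

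**Theorem 7.1.** *Let $d\ge1$, $0<\alpha\le1/40$ and $\delta\le\epsilon/(2L^2)$. The sample complexity of learning rectangles in $[N]^d$ under $(\epsilon,\delta)$-DP is $\Theta(dn^*/\alpha)$. For thresholds it is $\Theta(n^*/\alpha)$. The upper bounds are attained by proper learners, and the lower bounds hold for all learners.*

*Proof Sketch.* For the upper bound, locate each of the $2d$ faces with Theorem 5.4, and combine the results with Theorem 4.2.

For the lower bound, we use the encoding of Feldman and Xiao (2015), in which each example reveals a prefix of a random threshold. As in Fioravanti et al. (2024), the deepest stretch of bits that the classifier predicts well gives an interior point. We spread each input value over a whole block of bits. This avoids a Ramsey argument on the learner's $n$ examples, which would lose the factor $\log r$. ∎

## 8 Discussion and future directions

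We found the sample complexity of private interior points, thresholds and rectangles up to universal constants. The upper and lower bounds are measured in the same unit, the number of steps that the extremal test (2) takes to rise from $0$ to $1$.

Two questions remain. First, we did not optimize the constants, which are too large for practical use. It would be interesting to know the exact cost of one level of recursion. Second, our lower bounds assume $\delta\le\epsilon/(2L^2)$. Theorem 5.4 holds without this assumption, but we have not located the transition to the rate $1/\delta$.

Theorem 4.2 applies to arbitrary orders and mechanisms, so it may also sharpen other algorithms based on Reorder-Slice-Compute.

## 9 Detailed Proofs

**Proof of Lemma 5.3.** We use induction on $\ell$. When $\ell=0$, the threshold is unused, which gives part 1. Part 2 follows from Lemma 3.3, since $N\le2^k$ and a median has depth $2k$.

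Let $\ell\ge1$. For a multiset $C$ with $|C|\ge13k\ell+5k$, let $V(C,\theta)$ be the law of the node $v$. Then
$$V(C,\theta)=p\,\mathrm{Sel}(b_C)+(1-p)\,U(C,\theta),\qquad p=\phi_{\Gamma(C)-\theta},$$
where $U$ is the law produced by step 4. Terms with coefficient zero are omitted. We first show that
$$V(C,\theta)\preceq_{2,\,\ell\tau}V(C,\theta+1),\tag{4}$$
$$V(C,\theta)\preceq_{12,\,7(\ell+1)\tau}V(C',\theta+1)\quad\text{for adjacent }C,C'.\tag{5}$$

Take $C'=C$ for (4), and in both cases put $p'=\phi_{\Gamma(C')-\theta-1}$. Since $|\Gamma(C)-\Gamma(C')|\le1$, we have $1-p\le1-p'$. In particular, if $p<1$, then both $\Gamma(C)$ and $\Gamma(C')$ are below $5k$.

For (4), the recurrence (2) gives $p\le2p'+\tau$. The induction hypothesis gives $U(C,\theta)\preceq_{2,(\ell-1)\tau}U(C,\theta+1)$. Adding the two terms proves (4).

For (5), two steps of (2) give $p\le4p'+3\tau$. If $p>0$, then both $\Gamma(C)$ and $\Gamma(C')$ are at least $2k$. The number of nodes of positive balance is the number of distinct values minus one, so adding a point creates at most one such node. Lemma 3.3 therefore applies, and for every event $E$,
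$$p\,\mathrm{Sel}(b_C)(E)\le4p'\,\mathrm{Sel}(b_C)(E)+3\tau\le12p'\,\mathrm{Sel}(b_{C'})(E)+7\tau.$$
If $p<1$, then Lemmas 5.1 and 5.2 show that the two recursive calls have adjacent inputs, and that their outputs are sent to nodes by the same map. By induction,
$$(1-p)\,U(C,\theta)(E)\le12(1-p')\,U(C',\theta+1)(E)+7\ell\tau.$$
Adding these inequalities proves (5).

Part 1 follows from (4) by post-processing and averaging over $W_1,W_2$. For part 2, write $\{S,S'\}=\{S_0,S_0+\{x\}\}$. There are two cases.

*Case 1: $S_0$ has at least $2k$ points that are $\le x$, and at least $2k$ points that are $\ge x$.* Any count in the definition of depth that increases when $x$ is added is already at least $2k$. So $q_S=q_{S'}$, and the last selection is the same post-processing in both runs. For fixed $W_1,W_2$, the cores are adjacent by Lemma 4.1. The claim follows from (5).

*Case 2: otherwise.* Suppose that $S_0$ has fewer than $2k$ points that are $\le x$. The other possibility is handled in the same way with $W_2$. Write $C_S(i,j)$ for the core with buffers $i,j\in\{0,\dots,2k\}$. All such cores are large enough for Lemma 5.2. Since $x$ is among the $2k$ smallest points of $S_0+\{x\}$,
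$$C_S(W_1,W_2)=C_{S'}(W_1+\sigma,W_2),$$
where $\sigma=1$ if $S=S_0$, and $\sigma=-1$ otherwise.

In either case this is a core of $S_0$ with nonnegative buffers. By Lemma 5.2, every node $v$ obtained from it has a candidate of depth $2k$ in $S_0$. Let $F_S(v)$ be the probability that the last selection falls in $E$. Lemma 3.3 gives $F_S(v)\le3F_{S'}(v)+\tau$ for all such $v$.

Let $f(i)\in[0,1]$ be the mean of $F_{S'}(v)$ when $W_2\sim\nu$ and $v\sim V(C_{S'}(i,W_2),\theta+1)$. Using (4) and then Lemma 3.2,
$$\begin{aligned}
A(S,\theta)(E)&\le3\big(2\,\mathbb Ef(W_1+\sigma)+\ell\tau\big)+\tau\\
&\le3\big(4\,\mathbb Ef(W_1)+2\tau+\ell\tau\big)+\tau\\
&=12\,A(S',\theta+1)(E)+(3\ell+7)\tau.
\end{aligned}$$
Since $3\ell+7\le7(\ell+1)$, the induction is complete. ∎

**Proof of Theorem 5.4.** If $r<L$, release a random one of $n=\lceil1/\delta\rceil\le L/\epsilon+1$ records. This satisfies $(0,\delta)$-DP and always succeeds.

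Assume now that $r\ge L$, and put $k=\lceil\log(r(L+2)+1)\rceil=O(\log r)$. Then $(L+2)\tau\le1/r$ and $2^k\ge r+4$.

We claim that $\ell=\ell(N)\le L+1$. Let $j=\log^*N$ and $j_0=\log^*r\ge1$. If $j<j_0$, then $N<r$ and $\ell=0$. Otherwise, the successive domain sizes satisfy $N_0\le T_j$ and $N_{i+1}\le\log N_i+2$. By induction, $N_i\le T_{j-i}+4$ for $i\le j$. At $i=j-j_0+1\le L+1$, this gives $N_i\le T_{j_0-1}+4<r+4\le2^k$, proving the claim.

Draw $W_0\sim\nu$, set $\theta=2k+W_0$, and let $A(S)$ be the resulting output law. For adjacent valid inputs, Lemmas 5.3 and 3.2 give
$$A(S)(E)\le12\,\mathbb E\,A(S',\theta+1)(E)+7(\ell+1)\tau\le24\,A(S')(E)+19(\ell+1)\tau.$$
Let $n_0=13k(\ell+1)$. Two datasets of size $n_0$ that differ in one entry are adjacent to a common multiset of size $n_0+1$. By (1), the mechanism on $[N]^{n_0}$ satisfies $(\ln576,\ 475(\ell+1)\tau)$-DP.

Apply Proposition 2.2 with $n=\lceil575n_0/\epsilon\rceil=O(\epsilon^{-1}L\log r)$. The new privacy parameters are at most $\ln(1+\epsilon)\le\epsilon$ and $\epsilon(L+2)\tau\le\delta$. By Lemma 5.2, the output is an interior point of the subsample, and hence of the full dataset. ∎

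**Proof of Lemma 6.1.** Let $\mathrm{twr}_1(x)=x$ and $\mathrm{twr}_{t+1}(x)=2^{\mathrm{twr}_t(x)}$. We use the theorem of Erdős and Rado (1952), in the form given by Alon et al. (2019). If $s>t\ge2$, $c\ge2$ and $N\ge\mathrm{twr}_t(3sc\log c)$, then every coloring of the $t$-element subsets of $[N]$ with $c$ colors is constant on the $t$-element subsets of some set of size $s$.

Suppose that a smooth family has $P_A([\min A,\max A])\ge1/2$ for all $A$. Given
$$b_0<a_1<b_1<\dots<a_m<b_m,$$
put $A=\{a_1,\dots,a_m\}$. Color this $(2m+1)$-element set by the least $i$ with $P_A((b_{i-1},b_i])\ge1/(2m)$. Such an $i$ exists, since these intervals cover $[\min A,\max A]$.

Let $K=\lfloor4mr^{1/4}\rfloor+1$ and $s=2m-2+3K\le15r^{3/4}$. Then $3sm\log m\le45r^{7/4}\le2^r$. Also,
$$\log^*\mathrm{twr}_{2m+1}(2^r)=\log^*r+2m+1<\log^*N.$$
So there is a set of size $s$ on which the color is a constant $i$.

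Use its $2(i-1)$ smallest elements as the entries before $b_{i-1}$, and its $2(m-i)$ largest as the entries after $b_i$. Split the rest into $K$ consecutive triples, each serving as $(b_{i-1},a_i,b_i)$. This gives sets $A_1,\dots,A_K$ that differ only in position $i$, and disjoint intervals $E_1,\dots,E_K$ with $P_{A_j}(E_j)\ge1/(2m)$.

Since $r\ge4096$ and $m\le\sqrt r$, we have $2r^{-3/4}\le1/(4m)$. Smoothness gives $P_{A_1}(E_j)\ge1/(4mr^{1/4})$ for every $j$. These probabilities sum to more than one, a contradiction.

The smooth families form a compact convex set in finite dimension, and the success probability at each $A$ is linear on it. We have shown that the maximum over families of the minimum over $A$ is below $1/2$. The minimax theorem gives $\lambda$. ∎

**Proof of Theorem 7.1.** *Upper bound.* Any finite class $\mathcal C$ has a proper $(\epsilon,0)$-DP learner using $O(\log|\mathcal C|/(\alpha\epsilon))$ examples (Kasiviswanathan et al., 2011; Beimel et al., 2014). This settles the case $N<r$.

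For $N\ge r$, run a buffered slicing procedure on the positive examples, with parameters $(\epsilon/8,\delta/8)$ and one round per face. For the upper face in coordinate $i$, sort by decreasing $i$th coordinate, breaking ties lexicographically. Apply Theorem 5.4 on $\{0,\dots,N\}$ to the $i$th coordinates of the slice, reading $\bot$ as $0$. Treat the lower face symmetrically, reading $\bot$ as $N+1$. Return the rectangle with these faces. For thresholds, use only the upper face.

Changing one example changes the multiset of positive examples by at most two adjacency steps. By Theorem 4.2 and (1), the learner has privacy parameters $\epsilon/2$ and $(1+e^{\epsilon/4})(1+e^{\epsilon/8})\delta/8\le\delta$.

Each face is an interior point of its slice. So the returned rectangle is contained in the target, and it contains every positive example that survives all rounds. At most $K=O(dn^*)$ examples are deleted.

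Fix the buffers, and consider the deletions on $n+1$ independent examples. Mark the deleted examples, and one extreme survivor for each of the $2d$ faces. Leaving out an unmarked positive example does not change the deletions, and that example lies in the bounding box of the other survivors. Hence at most $K+2d$ positive examples fall outside the bounding box of the survivors obtained without them. By exchangeability, the expected error of the learner is at most $(K+2d)/(n+1)$. By Markov's inequality, $n\ge10(K+2d)/\alpha$ suffices.

*Lower bound.* Let $D=\lfloor\log N\rfloor$, and identify $\{0,1\}^D$ with $[2^D]$ in lexicographic order. Draw independent uniform strings $s^1,\dots,s^d$, and take the target $\prod_i[1,s^i]$. For $d=1$ this is a threshold.

Let $x_{ij}$ be the point whose $i$th coordinate is the string $s^i_1\cdots s^i_{j-1}10\cdots0$, and whose other coordinates take the smallest value. Its label is $s^i_j$. Given nonempty sets $J_1,\dots,J_d\subset[D]$, generate an example as follows. With probability $1-40\alpha$, take the smallest point of $[N]^d$, which is positive. Otherwise choose $i\in[d]$ and then $j\in J_i$ uniformly, and take $x_{ij}$.

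Let $g$ be the classifier returned by a learner with $n$ examples. Let $e_i$ be the fraction of $j\in J_i$ with $g(x_{ij})\ne s^i_j$. With probability at least $0.9$, the average of the $e_i$ is at most $1/40$. So for an independent uniform $i$,
$$\Pr(e_i\le1/4)\ge0.81.\tag{6}$$

Suppose that the sample depends on $s^i$ only through its first $j_0$ bits. For $j>j_0$, the point $x_{ij}$ is determined by earlier bits, while $s^i_j$ is a fresh fair bit. Therefore
$$\text{the indicators }I\{g(x_{ij})=s^i_j\},\ j>j_0,\text{ are independent fair bits.}\tag{7}$$

*Case 1: $L<64$.* Take every $J_i=[D]$, and fix an $i$ for which (6) holds. Replace each example on axis $i$ by the smallest point of $[N]^d$. By (7) and Hoeffding's inequality, the probability that $e_i\le1/4$ is then at most $\min\{1/2,e^{-D/8}\}$.

The number of replacements has mean $\mu=40\alpha n/d$, so it exceeds $10\mu$ with probability at most $0.1$. With $u=e^{10\mu\epsilon}$, Lemma 3.1 gives
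$$0.7\le u\min\{1/2,e^{-D/8}\}+(u-1)/r.$$
Since $r\ge2$, this implies $u\ge1.2$. Since $D\ge\frac12\log N$, it also implies $u\ge0.35M^{1/16}$, where $M=\min\{N,r\}$. Thus $u^7\ge1.2^6\cdot0.35M^{1/16}\ge M^{1/16}$. This gives $n=\Omega(d\log M/(\alpha\epsilon))$, as required.

*Case 2: $L\ge64$.* Take $m$ and $\kappa$ from (3), and let $G=\lfloor\sqrt D\rfloor$. Here $N$ is so large that $G\ge\log\log N$ and $Ge^{-G/8}\le0.1$. Hence $\log^*G\ge\log^*N-2\ge\log^*r+2m+2$. Let $\lambda$ be given by Lemma 6.1 on $[G]$. Split the first $G^2$ bit positions into $G$ consecutive blocks of length $G$.

For an $m$-element set $A\subset[G]$, define $P_A$ by the following experiment.

1. Choose $i$ uniformly and set $A_i=A$. Draw the sets $A_{i'}$, $i'\ne i$, independently from $\lambda$.
2. For every axis $i'$, let $J_{i'}$ be the union of the blocks indexed by $A_{i'}$. Draw the strings and the sample, and run the learner.
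3. Call a block *accurate* if $g(x_{ij})=s^i_j$ for at least $3/4$ of its positions $j$. Output the index of the last accurate block, or $1$ if there is none.

If $A\sim\lambda$, then $i$ is independent of $(A_1,\dots,A_d)$, so (6) holds. When $e_i\le1/4$, some block indexed by $A$ is accurate, and the output is at least $\min A$. By (7) and Hoeffding's inequality, the probability that any block after $\max A$ is accurate is at most $Ge^{-G/8}\le0.1$. Therefore $\mathbb E_{A\sim\lambda}P_A([\min A,\max A])\ge0.71$. By Lemma 6.1, this family is not smooth.

Now let $A$ and $A'$ differ in one position, and couple the two experiments with the same random choices. The samples differ only in examples drawn from that position on axis $i$. Their number is binomial with mean $\mu=40\alpha n/(dm)$. If $\mu\le e^{-9}\kappa$, this number exceeds $\kappa$ with probability at most
$$(e\mu/\kappa)^\kappa\le e^{-8\kappa}\le1/r.$$
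Given $i$ and the strings, the output is the same function of $g$ in both experiments. Lemma 3.1 and (3) would then give $P_A\preceq_{r^{1/4},\,r^{-3/4}+1/r}P_{A'}$, making the family smooth. Hence $\mu>e^{-9}\kappa$, and
$$n>\frac{e^{-9}\kappa md}{40\alpha}=\Omega\left(\frac{dL\log r}{\alpha\epsilon}\right)=\Omega\left(\frac{dn^*}{\alpha}\right).\qquad∎$$
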